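\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{times}

\title[Tight contact structures on hyperbolic L-spaces]{Tight contact structures on \\ hyperbolic L-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\Spc}{\mathrm{Spin}^c}

\begin{document}

\begin{abstract}
It is not known whether every closed hyperbolic $3$--manifold carries a tight contact structure. The main source of such structures, taut foliations, is unavailable for L-spaces. We show that the double branched cover of every quasi-alternating link carries a tight contact structure for each of its two orientations, and that these can be chosen Stein fillable when the link is alternating. We also show that, among the L-space Dehn fillings of an irreducible $3$--manifold with torus boundary, at most one has no positive tight contact structure. This bound is attained. The contact structures come from sutured hierarchies of knot exteriors and from Legendrian surgery diagrams, and Heegaard Floer homology detects their tightness.
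\end{abstract}

\maketitle

\section{Introduction}

A {\sl positive contact structure} on an oriented $3$--manifold $Y$ is the kernel $\xi$ of a $1$--form $\alpha$ such that $\alpha\wedge d\alpha$ is a positive volume form. It is {\sl tight} unless some embedded disk is tangent to $\xi$ at every point of its boundary. Deciding which closed manifolds carry a tight contact structure is one of the basic open problems of the subject. The answer depends on the orientation: the Poincar\'e sphere has a positive tight contact structure for only one of its two orientations \cite{EH}.

Only the hyperbolic case of the problem remains. Connected sums are governed by their summands \cite{C1}, and irreducible toroidal manifolds always carry tight contact structures \cite{C2,HKM2}. Among Seifert fibered spaces, the only exceptions are the $(2n-1)$--surgeries on the torus knots $T_{2,2n+1}$ \cite{LS2}. A hyperbolic manifold with a co-oriented taut foliation has tight contact structures for both orientations \cite{ET,Bo,KR}. An L-space has no such foliation \cite{OS1,Bo,KR}, and conjecturally every other hyperbolic manifold has one (see \cite{BGW,D}). So a hyperbolic manifold without a tight contact structure, if there is one, is expected to be an L-space.

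Tight contact structures on hyperbolic L-spaces have so far been found one family at a time. Stipsicz \cite{St} treated the Weeks manifold. Etg\"u \cite{E} treated a family containing the examples of Roberts, Shareshian and Stein \cite{RSS} and the laminar free manifolds of Fenley \cite{F}, and Min and Nonino \cite{MN} classified the tight structures on many of these. Other results cover various positive surgeries on knots and links in $S^3$ \cite{LS1,HP,MT,MS}, branched covers of certain transverse links \cite{BP}, and certain L-spaces with pseudo-Anosov flows \cite{BSZ}. Recently Li, Wan and Zhou \cite{LWZ} settled all negative surgeries on knots in $S^3$.

In this paper we give a construction that does not depend on a surgery diagram in $S^3$ and that treats both orientations. It applies to the two standard sources of L-spaces, branched covers and Dehn filling.

\begin{theorem}\label{qa}
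The double branched cover of a quasi-alternating link admits a positive tight contact structure for each of its two orientations. For a non-split alternating link, both structures can be chosen Stein fillable.
\end{theorem}

\begin{theorem}\label{fill}
Let $M$ be a compact, connected, oriented, irreducible $3$--manifold whose boundary is a torus. Among the Dehn fillings of $M$ that are L-spaces, at most one has no positive tight contact structure.
\end{theorem}

The exterior of $T_{2,2n+1}$ shows that Theorem~\ref{fill} is sharp. With several boundary components we have the following, where $|\mu|$ is the length of a slope in a fixed flat metric.

\begin{theorem}\label{multi}
Let $X$ be a compact, connected, oriented $3$--manifold bounded by $k$ tori. There is a constant $C$ with the following property. If $Y=X(\mu_1,\dots,\mu_k)$ is an L-space, the first filling core has irreducible exterior in $Y$, and
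$$|H_1(Y)|>C\,|\mu_2|\cdots|\mu_k|,$$
then $Y$ admits a positive tight contact structure for each of its two orientations.
\end{theorem}

The order of $H_1(Y)$ is a determinant, whose size for a generic filling is comparable to $|\mu_1|\cdots|\mu_k|$. The inequality therefore holds for generic long fillings.

The common source of these results is Proposition~\ref{main}, a criterion in terms of the knot Floer homology of a single knot in $Y$. For fibered knots the criterion is due to Hedden and Plamenevskaya \cite{HP}. We replace the fibration by a sutured hierarchy, following Honda, Kazez and Mati\'c \cite{HKM3}. The closest earlier use of hierarchies to obtain tight structures on closed manifolds is \cite{LWZ}. We do not settle the existence problem for all hyperbolic manifolds, and Remark~\ref{left} describes what is left.

\section{Hyperbolic $3$--manifolds with no taut foliation}

All Floer homology groups have coefficients in $\Z/2$. A rational homology sphere $Y$ is an {\sl L-space} if $\HF(Y,\mathfrak s)$ has dimension one for every $\Spc$ structure $\mathfrak s$. A connected sum is an L-space exactly when its summands are.

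Let $K$ be a knot in a rational homology sphere $Y$, with exterior $M$ and meridian $\mu$. The slope on $\partial M$ that is torsion in $H_1(M)$ is denoted by $\lambda$, and $\lambda\neq\mu$. The knot Floer homology $\HFK(Y,K)$ splits over the $\Spc$ structures of $Y$. It has a rational Alexander grading, whose values in a fixed $\Spc$ structure differ by integers. We call a class {\sl extremal} if it lies in the largest or in the smallest Alexander grading in which $\HFK(Y,K)$ is nonzero.

Forgetting either basepoint of a doubly pointed Heegaard diagram gives a spectral sequence from $\HFK(Y,K)$ to $\HF(Y)$. The differentials of one of the two lower the Alexander grading, and those of the other raise it. The knot is {\sl Floer simple} if $\dim\HFK(Y,K)=\dim\HF(Y)$, so that all these differentials vanish. Reversing the orientation of $Y$ dualizes both spectral sequences, and so preserves Floer simplicity.

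A $\Spc$ summand of $\HFK(Y,K)$ is a {\sl positive chain} if it has a basis
$$x_0,\ y_1,\ x_1,\ \dots,\ y_n,\ x_n \qquad (n\geq 0)$$
of strictly increasing Alexander gradings, such that the nonzero differentials are $y_i\mapsto x_{i-1}$ in one spectral sequence and $y_i\mapsto x_i$ in the other. The following theorem extends the description of L-space knots in \cite{OS4}.

\begin{theorem}[Rasmussen--Rasmussen {\cite[Theorem 1.6 and \S 3]{RR}}]\label{rr}
Suppose that a manifold $M$ with torus boundary has at least two L-space fillings.
\begin{enumerate}
\item The L-space slopes are either all slopes other than $\lambda$, or the slopes in a closed interval that does not contain $\lambda$.
\item Let $K$ be the core of an L-space filling $Y=M(\mu)$. If all surgeries on $K$ with sufficiently large positive integer framing are L-spaces, then every $\Spc$ summand of $\HFK(Y,K)$ is a positive chain.
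\item If $\mu$ is in the interior of the set of L-space slopes, then the core of $M(\mu)$ is Floer simple.
\end{enumerate}
\end{theorem}

Floer simple knots also arise from surfaces of small complexity. The next lemma is modeled on arguments of Rasmussen \cite{R} and Hedden \cite{He}. We write $\chi_-$ for the complexity that defines the Thurston norm.

\begin{lemma}\label{small}
Let $K$ be a knot in an L-space $Y$. If its exterior contains a properly embedded oriented surface $F$ with $\chi_-(F)<|\mu\cdot\partial F|$, then $K$ is Floer simple.
\end{lemma}

\begin{proof}
By the adjunction inequality (see \cite{NW}), the largest and smallest Alexander gradings of $\HFK(Y,K)$ differ by at most $1+\chi_-(F)/|\mu\cdot\partial F|<2$. So each $\Spc$ summand has the form $V_0\oplus V_1$, with $V_0$ and $V_1$ in consecutive gradings. The only possible differentials of the two spectral sequences are maps $d\colon V_1\to V_0$ and $d'\colon V_0\to V_1$. Each has one-dimensional homology, because $Y$ is an L-space. Hence they have the same rank $\rho$, and
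$$\dim V_0+\dim V_1=2\rho+1 .$$
Consider the terms of $\partial^2=0$, in the full knot complex, that cross each basepoint once. They give $dd'+d'd=0$ on $\HFK$. The first composite acts on $V_0$ and the second on $V_1$, so both vanish. Thus $\operatorname{im}d\subset\ker d'$, which gives $\dim V_0\geq2\rho$. Likewise $\dim V_1\geq 2\rho$. It follows that $4\rho\leq 2\rho+1$, so $\rho=0$.
\end{proof}

Finally we recall {\sl quasi-alternating} links \cite{OS3}. They form the smallest class that contains the unknot and satisfies the following rule. If the two resolutions $L_0,L_1$ of some crossing of $L$ belong to the class and
$$\det L=\det L_0+\det L_1,$$
then $L$ belongs to the class. Every non-split alternating link is quasi-alternating. The double branched cover $\Sigma(L)$ of a quasi-alternating link is an L-space with $|H_1(\Sigma(L))|=\det L$. These covers include hyperbolic manifolds of arbitrarily large volume, such as the cyclic branched covers of the figure-eight knot of order at least four.

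\section{Contact structures and Heegaard Floer invariants}

A positive contact structure $\xi$ on a closed manifold $Y$ has an invariant $c(\xi)\in\HF(-Y)$. It vanishes if $\xi$ is overtwisted and is nonzero if $\xi$ is Stein fillable \cite{OS2}. A contact structure $\zeta$ on a manifold $N$ with convex boundary and dividing set $\gamma$ has an invariant $EH(\zeta)\in SFH(-N,-\gamma)$, which also vanishes in the overtwisted case \cite{HKM3}. We use two known results about these invariants.

The first concerns a convex surface whose dividing set is {\sl $\partial$--parallel}. This means that each component of the dividing set is an arc that cuts off a half-disk containing no other component.

\begin{theorem}[Honda--Kazez--Mati\'c \cite{HKM1,HKM3}, Juh\'asz \cite{J}]\label{hkm}
\
\begin{enumerate}
\item Suppose that $(N,\gamma')$ is obtained from a balanced sutured manifold $(M,\gamma)$ by decomposing along a surface $F$, each component of which has boundary, and each boundary component of which meets $\gamma$. A contact structure $\zeta'$ on $(N,\gamma')$ glues up to a contact structure $\zeta$ on $(M,\gamma)$ in which $F$ is convex, with Legendrian boundary and $\partial$--parallel dividing set. There is an injection
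$$SFH(-N,-\gamma')\to SFH(-M,-\gamma)$$
that takes $EH(\zeta')$ to $EH(\zeta)$. Its image lies in an extreme level of the grading defined by $[F]$.
\item Every taut balanced sutured manifold carries a contact structure with nonzero $EH$ invariant.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 6.2]{HKM3} combined with the decomposition formula of \cite{J}. Part (2) is obtained by applying it along a sutured hierarchy \cite{G}, put in convex form as in \cite{HKM1}.

For the second result, let $K$ be a Legendrian knot in a contact rational homology sphere $(Y,\xi)$, and remove a standard neighborhood of $K$. There are two basic slices from the contact framing to the meridian, and they correspond to the two orientations of $K$. Attaching one of them gives a contact structure $\zeta$ on the exterior with two meridional dividing curves. The sutured Floer homology in which $EH(\zeta)$ lies is $\HFK(-Y,K)$.

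\begin{theorem}[Lisca--Ozsv\'ath--Stipsicz--Szab\'o \cite{LOSS}, Stipsicz--V\'ertesi \cite{SV}]\label{sv}
There is a doubly pointed Heegaard diagram for $(-Y,K)$ with a generator $\mathbf x$ that represents $EH(\zeta)$ in $\HFK(-Y,K)$. When one of the two basepoints is forgotten, $\mathbf x$ is a cycle that represents $c(\xi)$ in $\HF(-Y)$.
\end{theorem}

These papers take $K$ null-homologous, in order to have an integral Alexander grading. The statement above does not use this assumption. The diagram and the generator are read off from an open book that has $K$ as a non-separating curve on a page, and the identification with $EH(\zeta)$ is a comparison of partial open books. Both steps apply to any Legendrian knot.

\begin{proposition}\label{main}
Let $K$ be a knot with irreducible exterior in an oriented rational homology sphere $Y$. Suppose that no nonzero extremal class of $\HFK(-Y,K)$ is hit by a differential in either spectral sequence. Then $Y$ admits a positive contact structure $\xi$ with $c(\xi)\neq0$.

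In particular, if $K$ is Floer simple, then both $Y$ and $-Y$ admit such a structure.
\end{proposition}

\begin{proof}
Let $M$ be the exterior of $K$. If $M$ is a solid torus, then $Y$ is $S^3$ or a lens space, which has a Stein fillable contact structure. So assume that $\partial M$ is incompressible.

Choose an incompressible norm-minimizing surface $F$ that represents a generator of $H_2(M,\partial M)\cong\Z$. We may assume that $F$ has no closed components and that $\partial F$ consists of coherently oriented curves of slope $\lambda$. No component of $F$ is a disk.

Let $\gamma\subset\partial M$ be a pair of oppositely oriented meridians that meet $\partial F$ minimally. As $\lambda\ne\mu$, every component of $\partial F$ meets $\gamma$. Decompose $(M,\gamma)$ along $F$. In each annulus of $\partial M\setminus\partial F$, the arcs of $\gamma$ join up to form a single suture parallel to $\partial F$. The result is therefore $M$ cut along $F$, with the two copies of $F$ as its positive and negative regions. This sutured manifold is balanced, and it is taut because $M$ is irreducible and $F$ is incompressible and norm-minimizing.

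By Theorem~\ref{hkm}, there is a contact structure $\zeta$ on $(M,\gamma)$ in which $F$ is convex with $\partial$--parallel dividing set, and such that
$$0\neq EH(\zeta)\in SFH(-M,-\gamma)=\HFK(-Y,K).$$
The grading defined by $[F]$ is the Alexander grading, up to shift and scale, so this class is extremal. Since it is nonzero, $\zeta$ is tight.

We now close up $\zeta$. A $\partial$--parallel dividing arc on $F$ gives a bypass, possibly degenerate, attached to $\partial M$ along a curve of slope $\lambda$ \cite[Proposition 3.18]{Ho}. Push $\partial M$ into $M$ across this bypass. By \cite[Lemma 3.15]{Ho}, the new torus has two dividing curves, whose slope $s$ intersects $\mu$ once. The layer between the two tori is a basic slice $B$. Remove $B$ from $M$, and glue in a solid torus with meridian $\mu$. The dividing curves are longitudes of this solid torus, so the contact structure extends over it as the standard neighborhood of a Legendrian curve. We obtain a positive contact structure $\xi$ on $Y$ and a Legendrian representative of $K$. By construction, $\zeta$ is the complement of this Legendrian knot with the basic slice $B$ attached.

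Let $\mathbf x$ be the generator given by Theorem~\ref{sv}. It is a cycle in a filtered complex computing $\HF(-Y)$, and its class on the first page $\HFK(-Y,K)$ of the spectral sequence is nonzero and extremal. If $\mathbf x$ were a boundary, this class would be hit by a differential on some page. That is excluded by hypothesis, so $c(\xi)=[\mathbf x]\neq0$.

If $K$ is Floer simple, there are no differentials at all, for either orientation of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fill}]
We may assume that $M$ has at least two L-space fillings, so that Theorem~\ref{rr} applies. Let $Y=M(\mu)$ be one of them, with core $K$.

The slopes of large positive integer surgeries on $K$ converge to $\mu$ from one side. This side is determined by the orientation of $\partial M$ and does not depend on $\mu$. Hence these slopes are eventually L-space slopes, unless $\mu$ is one particular endpoint of the interval in Theorem~\ref{rr}(1).

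For every other $\mu$, each $\Spc$ summand of $\HFK(Y,K)$ is a positive chain. The differentials for $-Y$ are dual to those for $Y$, so they go from the duals of the $x_i$ to the duals of the $y_i$. An extremal class is a sum of duals of ends $x_0$ or $x_n$ of chains, so it is not hit. Proposition~\ref{main} gives a positive tight contact structure on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{multi}]
Since $Y$ is a rational homology sphere, $H_2(X,\partial X)\cong H^1(X)$ is free of rank $k$. Fix a basis $\alpha_1,\dots,\alpha_k$, and let $D$ be the matrix with entries $D_{ij}=\mu_i\cdot\partial\alpha_j$. Then
$$|H_1(Y)|=|\det D|\cdot|\operatorname{Tors}H_1(X)|,$$
and the entries in the $i$th row of $D$ are $O(|\mu_i|)$. Here and below the implied constants depend only on $X$.

Let $\alpha$ be the combination of the $\alpha_j$ whose coefficients are the cofactors of the first row of $D$. Then
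$$\mu_1\cdot\partial\alpha=\det D \qquad\text{and}\qquad \mu_i\cdot\partial\alpha=0\quad (i\geq2).$$
The Thurston norm of $\alpha$ is $O(|\mu_2|\cdots|\mu_k|)$. Represent $\alpha$ by a norm-minimizing surface with coherently oriented essential boundary on each torus. For $i\geq2$, its boundary on the $i$th torus consists of copies of $\mu_i$, which we cap off with disks. This gives a surface $F$ in the exterior of the first core, with
$$\chi_-(F)=O(|\mu_2|\cdots|\mu_k|), \qquad |\mu_1\cdot\partial F|=|\det D| .$$
If $C$ is large enough, then $\chi_-(F)<|\mu_1\cdot\partial F|$. The core is Floer simple by Lemma~\ref{small}, and Proposition~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{qa}]
Let $\mathcal T$ be the class of closed manifolds that have a positive contact structure with nonzero invariant for each orientation. A tight contact structure on a connected sum is a connected sum of contact structures \cite{C1}. The invariant of a connected sum is the tensor product of the invariants, as one sees from a boundary connected sum of open books. Hence a connected sum belongs to $\mathcal T$ if and only if its summands do.

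We prove that $\Sigma(L)\in\mathcal T$ by induction along the definition of quasi-alternating links. The unknot gives $S^3$. For the inductive step, let $M$ be the double branched cover of the complement of a small ball around the chosen crossing. It has torus boundary, and
$$\Sigma(L_0)=M(s_0),\qquad \Sigma(L_1)=M(s_1),\qquad \Sigma(L)=M(s_0+s_1)$$
for a suitable basis $s_0,s_1$ of $H_1(\partial M)$.

The manifold $M$ may be reducible, so write $M=M'\#Z$, where $M'$ is irreducible with torus boundary and $Z$ is closed. Since $Z$ is a summand of $\Sigma(L_0)$, it belongs to $\mathcal T$. It remains to show that $M'(s_0+s_1)\in\mathcal T$.

Both $M'(s_0)$ and $M'(s_1)$ are L-spaces. The order of $H_1(M(s))$ is a constant multiple of $|s\cdot\lambda|$. The equation $\det L=\det L_0+\det L_1$ therefore says that the nonzero numbers $s_0\cdot\lambda$ and $s_1\cdot\lambda$ have the same sign. So the arc of slopes $as_0+bs_1$ with $a,b\geq0$ misses $\lambda$. By Theorem~\ref{rr}(1), this arc consists of L-space slopes of $M'$, and $s_0+s_1$ is in its interior. The core of $M'(s_0+s_1)$ is Floer simple by Theorem~\ref{rr}(3), and its exterior $M'$ is irreducible. Proposition~\ref{main} shows that $M'(s_0+s_1)\in\mathcal T$.
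\end{proof}

For alternating links we use Legendrian surgery diagrams instead. Let $G$ be a loopless $2$--connected plane graph with at least two edges, where multiple edges are allowed. Fix an edge $e$ with endpoints $s$ and $t$. We associate to $G$ a framed link as follows.
\begin{itemize}
\item Each vertex $v\neq s$ gives an unknot $U_v$ that bounds a small disk around $v$. It is oriented counterclockwise and has framing $-\deg v$.
\item Each edge not incident to $s$ gives a clasp between the two corresponding unknots, with both crossings positive.
\end{itemize}
Let $W_G$ be the resulting $2$--handlebody. Suppose that $G$ is a checkerboard graph of a reduced prime alternating diagram of $L$. Then $\partial W_G$ is $\Sigma(L)$ with one of its orientations, and the other checkerboard graph gives the opposite orientation \cite[\S3]{OS3}.

A {\sl bipolar orientation} of $G$ is an acyclic orientation whose only source is $s$ and whose only sink is $t$. Their number $\beta(G)$ is the coefficient of $x$ in the Tutte polynomial of $G$, and it is positive \cite{GZ}.

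\begin{proposition}\label{stein}
Every bipolar orientation of $G$ determines a Stein structure on $W_G$. The $\beta(G)$ contact structures induced on $\partial W_G$ are pairwise non-isotopic.
\end{proposition}

\begin{proof}
The framed link depends only on the embedding of $G$ in $S^2$, so we may assume that $e$ lies on the outer face. Given a bipolar orientation, the plane graph can be redrawn so that every edge runs monotonically from left to right \cite{DT}.

Around each vertex $v\neq s,t$, draw a disk with one finger along each incident edge. There are $a_v\geq1$ fingers pointing left, along the incoming edges, and $b_v\geq1$ fingers pointing right. At $t$ do the same, but replace the finger along $e$ by one short finger pointing right. Thus $a_t=\deg t-1\geq1$ and $b_t=1$. In every case $a_v+b_v=\deg v$.

Make the boundary of each disk a front. It has one cusp at the tip of each finger, and one cusp between any two adjacent fingers that point the same way. The front has no self-crossings, and the number of its cusps is
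$$(2a_v-1)+(2b_v-1)=2\deg v-2 .$$
When it is traversed counterclockwise, the $2a_v-1$ cusps on the left are passed downwards and the others upwards. So it represents a Legendrian unknot with
$$tb=1-\deg v,\qquad rot=a_v-b_v .$$

Keep the fingers along edges incident to $s$ short. Along every other edge, extend the two fingers until their tips just overlap. This creates two crossings, with a different component on top at each, so it creates a clasp. At the upper crossing both strands point left, and at the lower one both point right. Hence both crossings are positive.

We have realized the link $\bigcup U_v$ as a Legendrian link on which each framing $-\deg v$ equals $tb-1$. By the theorem of Eliashberg (see \cite{Go}), $W_G$ has a Stein structure whose first Chern class takes the value $a_v-b_v$ on the handle attached along $U_v$.

This Chern class determines the in-degree of every vertex of $G$. Two acyclic orientations with the same in-degrees are equal. Indeed, the edges on which they differ form a directed graph with equal in-degree and out-degree at each vertex, and if nonempty this graph contains a directed cycle. So different bipolar orientations give different Chern classes. By \cite{LM}, they give non-isotopic contact structures on the boundary.
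\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{qa}]
A reduced diagram of a nontrivial non-split alternating link is a connected sum of reduced prime alternating diagrams. The checkerboard graphs of these are loopless and $2$--connected. By Proposition~\ref{stein}, each corresponding summand of $\Sigma(L)$ is Stein fillable with both orientations. A boundary connected sum of Stein domains is again a Stein domain.
\end{proof}

\begin{remark}
The manifolds in \cite{E} are surgeries on the Whitehead link. The $(r_1,r_2)$--surgery on this link is an L-space whenever $r_1,r_2\geq1$ \cite{Sa}. If $r_2>1$, then $r_2$ is an interior L-space slope of the irreducible manifold obtained by filling the first cusp, and the same holds with the two cusps exchanged. By Theorem~\ref{rr}(3) and Proposition~\ref{main}, all of these L-spaces carry tight contact structures for both orientations, except for the Poincar\'e sphere at $(1,1)$.
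\end{remark}

\begin{remark}
Let $Y\neq S^3$ be an irreducible rational homology sphere with a Heegaard diagram that has exactly $\dim\HF(Y)$ generators. Strong L-spaces \cite{GL} are examples. Every pair of basepoints on such a diagram defines a Floer simple knot. The knots defined by basepoints on the two sides of the $\alpha$--curves are conjugate to a set of generators of $\pi_1(Y)$. One of them is therefore essential, and so has irreducible exterior. Hence $Y$ carries tight contact structures for both orientations.
\end{remark}

\begin{remark}\label{left}
Two kinds of hyperbolic manifold are not reached by these arguments. The first consists of non-L-spaces for which no taut foliation is known. If the L-space conjecture holds, they all have one, and Theorem~\ref{fill} then says that at most one hyperbolic filling of $M$ has no positive tight contact structure. The second consists of L-spaces in which no knot with irreducible exterior has L-space surgeries for all large positive framings. The proof of Theorem~\ref{fill} shows that any L-space without a positive tight contact structure is of this second kind.
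\end{remark}

\end{document}
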